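\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\numberwithin{equation}{section}

\begin{document}
\title[The Airy process and the Lambda-determinant]{The Airy process on the arctic curve of the inhomogeneous Lambda-determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the frozen boundary of the random alternating sign matrices attached to the inhomogeneous Lambda-determinant converges to the Airy process, for slowly varying coefficients. The result holds for the Aztec diamond with arbitrary smooth edge weights, provided the continuum limit of the $T$-system stays smooth. The proof needs no correlation kernel for these weights: along every light ray, the $T$-system reduces to one and the same KP equation.
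\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Robbins and Rumsey \cite{RR} deformed Dodgson condensation by one parameter, and expanded the resulting Lambda-determinant over Alternating Sign Matrices (ASM). Di Francesco \cite{DF} let two coefficients $\lambda_i,\mu_j$ of the underlying $T$-system depend on position. When they are positive, the terms of his determinant define a random ASM, which comes from a random domino tiling of the Aztec diamond \cite{EKLP,Spe}. For constant coefficients the tiling is frozen outside an ellipse. The last section of \cite{DF} asks how inhomogeneous coefficients affect this arctic curve, and whether they can be combined with spectral parameters.

For uniform weights, Johansson \cite{J05} proved that the frozen boundary fluctuates on the scale $n^{1/3}$ according to the Airy process $\mathcal A$ of \cite{PS}, a stationary process with GUE Tracy--Widom marginals. This limit is expected to be universal. It is now known for uniform lozenge tilings of polygons \cite{AH}, for uniform ASMs \cite{Li,Liao}, and for a range of homogeneous six-vertex weights \cite{Arc}. For non-constant weights, the asymptotic analysis of the Aztec diamond has relied on integrals over a spectral curve of fixed genus \cite{BB,BdT}; see also \cite{Ste} for slowly varying spectral parameters. For general weights the genus grows with $n$, and we know of no earlier result on their edge fluctuations.

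In this paper we prove the Airy limit for an open set of weights depending freely on two macroscopic variables.

Let $\mathcal G_n$ be the Aztec diamond graph, with vertices $(a,a')\in(\Z+\frac12)^2$, $|a|+|a'|\le n-1$. Faces of the square lattice are labelled by their centers $(i,j)$, and those with $i+j=n$ mod $2$ are called \emph{cells}. Each edge is the north, south, east or west side of exactly one cell, and has type $N,S,E,W$ accordingly. Fix smooth positive functions $w_N,w_S,w_E,w_W$ on $\R^2$, and give an edge of type $*$ with midpoint $P$ the weight $w_*(P/n)$. We sample a perfect matching $M$ with probability proportional to the product $w(M)$ of its weights. The model of \cite{DF} with $\lambda_i=\lambda(i/n)$, $\mu_j=\mu(j/n)$ is the case $w_N=\lambda(x)$, $w_E=\mu(y)$, $w_S=w_W=1$.

Each edge of $M$ not of type $N$ joins the north sides of two cells. Drawing a step between these cells gives $n-1$ disjoint paths with steps $(1,\pm1)$ and $(2,0)$. Above the top path only type $N$ occurs. We write $y=Y^{(n)}(x)$ for the top path shrunk by a factor $n$. It is the boundary of the north frozen corner. Set
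$$\lambda=w_N(x,y+t)\,w_S(x,y-t),\qquad \mu=w_E(x+t,y)\,w_W(x-t,y),$$
and let $\Pi$ be the pyramid $\{t\ge0,\ |x|+|y|\le 1-t\}$, with apex $(0,0,1)$.

\begin{defn}
The weights are \emph{admissible} if the Cauchy problem
\begin{equation}\label{pde}
e^{F_{tt}}=\lambda\, e^{F_{xx}}+\mu\, e^{F_{yy}},\qquad F|_{t=0}=F_t|_{t=0}=0,
\end{equation}
has a smooth solution in a neighborhood of $\Pi$. We then put
$$p=\lambda e^{F_{xx}-F_{tt}},\qquad q=1-p,\qquad \Box=\partial_t^2-p\,\partial_x^2-q\,\partial_y^2 .$$
\end{defn}

A \emph{ray} is a null bicharacteristic of $\Box$ through the apex, in the north sector. Explicitly, it is a solution for $t\in[0,1]$ of
\begin{equation}\label{ray}
(\dot x,\dot y)=-\frac{(p\nu_x,q\nu_y)}{\nu_t},\qquad
(\dot\nu_x,\dot\nu_y)=\frac{\nu_x^2-\nu_y^2}{2\nu_t}\,(p_x,p_y),
\end{equation}
where $\nu_t=(p\nu_x^2+q\nu_y^2)^{1/2}$, such that $x=y=0$ and $|\nu_x|<\nu_y$ at $t=1$. We regard $\nu=(\nu_x,\nu_y,\nu_t)$ as a covector. Our main result is the following.

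\begin{thm}\label{main}
Let the weights be admissible. The points reached by the rays at $t=0$ form a smooth arc $y=Y(x)$ joining the two upper sides of the square $|x|+|y|\le1$. Fix a ray, with endpoint $(x_0,Y(x_0))$, and set
$$\Gamma=\int_0^1\frac{pq(\nu_y^2-\nu_x^2)^2}{2\nu_t}\,dt,\qquad
\ell_\perp=\frac{\Gamma^{1/3}}{\nu_y}\Big|_{t=0},\qquad
\ell_\parallel=\frac{2\,\Gamma^{2/3}\nu_y}{\nu_t(\nu_y^2-\nu_x^2)}\Big|_{t=0}.$$
Then, as $n\to\infty$, the process
$$\gamma_n(u)=\frac{n^{2/3}}{\ell_\perp}\,\big(Y^{(n)}-Y\big)\big(x_0+\ell_\parallel\, n^{-1/3}u\big)$$
converges in law to the Airy process $\mathcal A(u)$, for the topology of uniform convergence on compact sets.
\end{thm}

The other three corners follow by rotation. The lower paths have a universal limit too (Proposition \ref{univ}). Admissibility is an open condition, but it is a real restriction; Section 6 gives examples of both kinds. For uniform weights and $x_0=0$ one finds $\ell_\perp=2^{-5/6}$ and $\ell_\parallel=2^{-1/6}$. In that case, convergence of the finite-dimensional distributions is \cite[Theorem 1.1]{J05}. We use it to identify the limit.

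The proof treats the Laplace transform of the height function as a perturbed solution of the $T$-system. Several ingredients have precedents. The linearized recurrence was used for limit shapes in \cite{CEP,DF,DFS}; see also \cite{CR}. Passing from high-order approximate solutions to exact ones is Strang's method \cite{Str}. The KP limit of the constant coefficient $T$-system goes back to Hirota and Miwa \cite{Hir,Miw}, and Quastel and Remenik \cite{QR} showed that KP governs Airy-type distributions. The geometry of Section 3 is an instance of that of dispersionless integrable equations \cite{TT,FK}. Exponential weights are used as in \cite{PW}, and the resampling of Section 5 follows \cite{CH}.

Section 2 derives an exact error formula for the $T$-system. Section 3 constructs coordinates adapted to a ray, and shows that the tiling is frozen at distance $n^{1/3+\delta}$ beyond the arc. Section 4 expresses the limiting cumulants of the height function through the KP equation. Section 5 proves Theorem \ref{main}, and Section 6 contains examples and open questions.

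\section{The $T$-system with slowly varying coefficients}

\subsection{Matchings and Alternating Sign Matrices}

Let $\Pi_n$ be the set of $(i,j,k)\in\Z^3\cap n\Pi$ with $i+j+k=n$ mod $2$. We call $k$ the level. On $\Pi_n$ consider
\begin{equation}\label{tsys}
T_{i,j,k+1}T_{i,j,k-1}=\lambda_{i,j,k}\,T_{i+1,j,k}T_{i-1,j,k}+\mu_{i,j,k}\,T_{i,j+1,k}T_{i,j-1,k},
\end{equation}
where $\lambda_{i,j,k},\mu_{i,j,k}$ are the values of $\lambda,\mu$ at $(i,j,k-\frac12)/n$. For $|i|+|j|\le n-1$, let $t_{i,j}$ be $T_{i,j,0}$ on cells and $T_{i,j,1}$ on the other faces. Let $e_{i,j}\in\{1,0,-1\}$ be $1$ minus the number of edges of $M$ on the face $(i,j)$. Speyer's formula \cite{Spe} states that
\begin{equation}\label{speyer}
T_{0,0,n}=\sum_M w(M)\prod_{i,j}t_{i,j}^{\,e_{i,j}} .
\end{equation}
The exponents on the faces of level $1$ form an $n\times n$ ASM, rotated by $\pi/4$ \cite{EKLP}, which we denote by $b$. For the weights of \cite{DF} and $T_{i,j,0}=1$, \eqref{speyer} is the Lambda-determinant of the matrix placed on level $1$.

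For a cell $(i,j)$, let $H_{i,j}$ be the number of paths passing through or above it. On the other faces with $j\geq0$ we have
\begin{equation}\label{bH}
b_{i,j}=H_{i,j+1}+H_{i,j-1}-H_{i+1,j}-H_{i-1,j}.
\end{equation}
Indeed, both sides equal the indicator that $(i,j-1)$ is visited, minus the number of steps with both ends in $\{(i\pm1,j),(i,j-1)\}$. Hence, for $j\geq0$, $H_{i,j}$ is the sum of the entries of $b$ in the quadrant $j'-j>|i'-i|$. Recall that corner sums of an ASM are non-negative, increase with the quadrant, and vanish only if all entries of the quadrant vanish.

\subsection{An exact error formula}

From now on $T$ is the solution with $T_{i,j,0}=T_{i,j,1}=1$. Put
$$p_{i,j,k}=1-q_{i,j,k}=\lambda_{i,j,k}\frac{T_{i+1,j,k}T_{i-1,j,k}}{T_{i,j,k+1}T_{i,j,k-1}} .$$
The recurrence started from levels $k-1,k$ again has the form \eqref{tsys}, with translated edge weights. So \eqref{speyer} also expands $T_{0,0,n}$ in the variables of these two levels, as a sum over matchings of a smaller diamond. Let $\PP_k$ be the probability measure proportional to the terms of this sum. Thus $\PP_1$ is our model, and under $\PP_k$ the exponents on level $k$ form an ASM $b$.

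For a real function $f$ on $\Pi_n$, let $Q_k(f)$ be the sum of the values of $f$ on levels $k-1,k$, each multiplied by its exponent $e_{i,j}$. Define the residual
\begin{multline*}
R[f]_{i,j,k}=f_{i,j,k+1}+f_{i,j,k-1}\\
-\log\big(p_{i,j,k}\,e^{f_{i+1,j,k}+f_{i-1,j,k}}+q_{i,j,k}\,e^{f_{i,j+1,k}+f_{i,j-1,k}}\big).
\end{multline*}
It vanishes exactly when $Te^f$ solves \eqref{tsys}.

\begin{lemma}\label{error}
Let $E_k=\sum_{i,j}b_{i,j}R[f]_{i,j,k}$, a random variable under $\PP_{k+1}$. For $1\le k_0\le n$,
$$f_{0,0,n}-\log\E_{k_0}e^{Q_{k_0}(f)}=\sum_{k=k_0}^{n-1}\log\frac{\E_{k+1}\,e^{Q_{k+1}(f)}}{\E_{k+1}\,e^{Q_{k+1}(f)-E_k}} .$$
In particular, the left side is at most $\sum|R[f]_{i,j,k}|$ in absolute value.
\end{lemma}
\begin{proof}
By \eqref{speyer}, $T_{0,0,n}\E_ke^{Q_k(f)}$ is the value at $(0,0,n)$ of the solution that equals $Te^f$ on levels $k-1,k$. On level $k+1$ this solution equals $Te^{f-R[f]}$. Hence $\E_ke^{Q_k(f)}=\E_{k+1}e^{Q_{k+1}(f)-E_k}$. The sum telescopes, and $Q_n(f)=f_{0,0,n}$.
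\end{proof}

\subsection{Expansion of the solution}

We assume henceforth that the weights are admissible.

\begin{prop}\label{back}
There are smooth functions $p_0=p,p_1,p_2,\dots$ on $\Pi$ such that, for every $L$ and uniformly in $i,j,k$,
$$p_{i,j,k}=\sum_{l=0}^Ln^{-l}p_l(i/n,j/n,k/n)+O(n^{-L-1}).$$
\end{prop}
\begin{proof}
Look for $\log T$ in the form $n^2\tilde F(i/n,j/n,k/n)$, with $\tilde F=\sum_{l\le L}n^{-l}F_l$ and $F_0=F$. Take the logarithm of \eqref{tsys} and expand it by Taylor's formula. Order $0$ is \eqref{pde}, and order $n^{-l}$ prescribes $\Box F_l$ in terms of $F_0,\dots,F_{l-1}$. The conditions $\tilde F|_{t=0}=0$ and $\tilde F|_{t=1/n}=O(n^{-L-2})$ prescribe the Cauchy data of $F_l$ in the same way. These linear problems have smooth solutions on $\Pi$: extend the coefficients and data to $\R^2\times[0,1]$, solve, and restrict.

Now $f=n^2\tilde F-\log T$ vanishes on level $0$, is $O(n^{-L})$ on level $1$, and has $R[f]=O(n^{-L-1})$. Lemma \ref{error}, applied with any point of $\Pi_n$ as the apex, gives $f=O(n^{2-L})$. As $L$ is arbitrary, the claim follows.
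\end{proof}

\section{Rays and the frozen corner}

\subsection{A closed two-form}

Write $p=\cos^2\al$, $q=\sin^2\al$ with $0<\al<\pi/2$, and for covectors put $\langle a,a'\rangle=a_ta'_t-pa_xa'_x-qa_ya'_y$. The operators $\partial_t^2-\partial_y^2$ and $\partial_t^2-\partial_x^2$ annihilate $\log\lambda$ and $\log\mu$ respectively. Therefore
$$(\partial_t^2-\partial_y^2)\log p=(\partial_t^2-\partial_x^2)\log q .$$
This says that the following two-form is closed:
$$\mathcal B=\al_x\cot\al\;dy\wedge dt+\al_y\tan\al\;dt\wedge dx-\frac{\al_t}{\sin\al\cos\al}\,dx\wedge dy .$$
Introduce a fourth variable $\theta\in(\al,\pi-\al)$, put $D=\sin^2\theta-\sin^2\al>0$, and define
\begin{align*}
\beta&=\sin\al\cos\theta\,dx+\cos\al\sin\theta\,dy+\sin\al\cos\al\,dt,\\
\tilde\beta&=\cos\al\sin\theta\,dx+\sin\al\cos\theta\,dy+\sin\theta\cos\theta\,dt,\\
\kappa&=-\Big(\al_y+\al_t\frac{\sin\theta}{\sin\al}\Big)dx-\Big(\al_x+\al_t\frac{\cos\theta}{\cos\al}\Big)dy
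-\Big(\al_x\frac{\sin\theta}{\sin\al}+\al_y\frac{\cos\theta}{\cos\al}\Big)dt,\\
2\Theta&=\log\frac{\sin\theta+\sin\al}{\sin\theta-\sin\al}\,dx+\log\frac{\cos\al+\cos\theta}{\cos\al-\cos\theta}\,dy
+\log\frac{\sin(\theta+\al)}{\sin(\theta-\al)}\,dt .
\end{align*}
With primes denoting $\partial_\theta$, we have $\beta_y^2-\beta_x^2=D$ and
\begin{equation}\label{null}
\langle\beta,\beta\rangle=\langle\beta,\beta'\rangle=0,\qquad \langle\beta,\beta''\rangle=-\langle\beta',\beta'\rangle=pq .
\end{equation}
The components of $\Theta$ satisfy
\begin{equation}\label{dTheta}
d\Theta_a=D^{-1}(\tilde\beta_a\,d\al-\beta_a\,d\theta),\qquad a=x,y,t .
\end{equation}
Comparing the coefficients of $\al_x,\al_y,\al_t$, one checks that
\begin{equation}\label{kap}
\kappa\wedge\beta=d\al\wedge\tilde\beta+D\,\mathcal B,\qquad \langle\kappa,\beta\rangle=\langle d\al,\tilde\beta\rangle .
\end{equation}
With $\omega=d\theta-\kappa$, these identities give
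\begin{equation}\label{Omega}
d\Theta+\mathcal B=-D^{-1}\,\omega\wedge\beta .
\end{equation}
The left side is closed. So the planes $\omega=\beta=0$ are tangent to a foliation of $(x,y,t,\theta)$-space.

\subsection{Coordinates along a ray}

The solutions of \eqref{ray} with $\nu_x=\pm\nu_y$ have constant $\nu$, and run in the two northern faces of $\Pi$. Hence a ray satisfies $|\nu_x|<\nu_y$ at all times. It has $|\dot x|+|\dot y|<1$ and $\dot y<0$, so it stays in $\Pi$, with $y>0$ for $t<1$. Fix a ray and put $\Lambda=pq(\nu_y^2-\nu_x^2)^2$ along it.

\begin{lemma}\label{coord}
On a neighborhood $\mathcal U$ of the ray there are coordinates $(\Sigma,\Upsilon,t)$, with $\Sigma=\Upsilon=0$ on the ray, such that:
\begin{enumerate}
\item $\langle d\Sigma,d\Sigma\rangle=\langle d\Sigma,d\Upsilon\rangle=\Box\Sigma=0$ in $\mathcal U$.
\item On the ray, $d\Sigma=-\nu$, $\langle d\Upsilon,d\Upsilon\rangle=-\Lambda$, and
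$\nu_y\Upsilon_x-\nu_x\Upsilon_y=\nu_t(\nu_y^2-\nu_x^2)$.
\item At each time $t<1$, the neighboring rays trace a regular curve, whose tangent at the given ray is annihilated by $\nu$. At $t=0$ this curve satisfies $\Sigma=\Upsilon^2/(4\Gamma)+O(\Upsilon^3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be the vector field defined by $\omega(V)=0$ and $a(V)=\langle a,\beta\rangle/\sqrt{pq}$ for $a=dx,dy,dt$. Then $dt(V)=1$ and $\beta(V)=\beta'(V)=0$, so $V$ is tangent to the foliation. By \eqref{kap}, $d\theta(V)=\langle d\al,\tilde\beta\rangle/\sqrt{pq}$. As $\tilde\beta=\beta$ at $\theta=\al$ and $\tilde\beta=-\beta$ at $\theta=\pi-\al$, orbits never reach these two boundaries. Consider the orbit that starts above the apex with $\beta$ proportional to $\nu$.

Near its starting point choose a function $Z$, constant on leaves, with $Z=0$ and $Z_\theta>0$ at that point. Extend $Z$ along the orbit by the flow of $V$. By integrability, the Lie derivative $i_Vd\beta$ of $\beta$ is a combination of $\omega$ and $\beta$. Its $d\theta$ component is $-\beta'(V)=0$, so it is a multiple of $\beta$. Hence the condition $dZ\wedge\beta\ne0$ is preserved by the flow. Since $dZ$ is a combination of $\omega$ and $\beta$, this means that $Z_\theta>0$ along the whole orbit.

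We may therefore solve $Z=\zeta$ for $\theta=\theta(x,y,t;\zeta)$, for small $\zeta$, in a tube $\mathcal U$ around the projected orbit. On each such graph $\omega$ is a multiple of $\beta$. Let $\Theta^\zeta$ be the restriction of $\Theta$ to the graph. By \eqref{Omega}, $d\Theta^\zeta=-\mathcal B$. By \eqref{null}--\eqref{kap},
$$\partial_t\Theta^\zeta_t-p\,\partial_x\Theta^\zeta_x-q\,\partial_y\Theta^\zeta_y
=D^{-1}\big(\langle d\al,\tilde\beta\rangle-\langle\kappa,\beta\rangle\big)=0 .$$
Thus $\Theta^\zeta-\Theta^0=dS$, where $\Box S=0$ and $S$ vanishes at the apex for all $\zeta$. Put $S_r=\partial_\zeta^rS$ and $m=\partial_\zeta\theta/D>0$. Then \eqref{dTheta} gives
$$dS_1=-m\beta,\qquad dS_2\equiv-m^2D\,\beta'\ \ ({\rm mod}\ \beta),\qquad dS_3\equiv-m^3D^2\beta''\ \ ({\rm mod}\ \beta,\beta').$$
Take $\Sigma=S_1$ and $\Upsilon=S_2$ at $\zeta=0$. Then (1) follows from \eqref{null}. In particular $\Sigma$ solves the eikonal equation, with characteristic direction $V$. So the projected orbit, with the covector $-d\Sigma$, solves \eqref{ray}. After multiplying $Z$ by a constant, it is the given ray and $\nu=m\beta$. Statement (2) is now a substitution.

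Let $P(t,\zeta)$ be the ray issued from the apex with $Z=\zeta$. Along it $S_1(\cdot\,;\zeta)=S_2(\cdot\,;\zeta)=0$, while
$$\frac{d}{dt}S_3=-m^3D^2\sqrt{pq}=-\Lambda/\nu_t .$$
Hence $S_3>0$ for $t<1$, and $S_3=2\Gamma$ at $t=\zeta=0$. Differentiating $S_1=S_2=0$ in $\zeta$ gives $dS_1(\partial_\zeta P)=0$ and $dS_2(\partial_\zeta P)=-S_3\ne0$. Finally, Taylor's formula in $\zeta$ gives $\Upsilon=-\zeta S_3+O(\zeta^2)$ and $\Sigma=\frac12\zeta^2S_3+O(\zeta^3)$ at $P(0,\zeta)$. This proves (3).
\end{proof}

By (3), for $t<1$ the rays trace a regular curve of slope $-\nu_x/\nu_y\in(-1,1)$. It is therefore a graph $y=Y_t(x)$ joining the two upper sides of the square $|x|+|y|\le1-t$. With $Y=Y_0$, this proves the first assertion of Theorem \ref{main}. We extend $Y_t$ by $1-t-|x|$ outside its interval. It is then $1$-Lipschitz in $x$ and in $t$.

\begin{lemma}\label{side}
After shrinking $\mathcal U$, there is $c>0$ such that $y-Y_t(x)\ge c|\Sigma|$ at all points of $\mathcal U\cap\Pi$ where $\Sigma<0$.
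\end{lemma}
\begin{proof}
We may assume $\Sigma_y<-|\Sigma_x|$ in $\mathcal U$. It then suffices to show that $\Sigma\ge0$ on the graph of $Y_t$ near the ray. By the Cauchy--Schwarz inequality, $\Sigma$ is non-increasing in $t$ along any ray inside $\mathcal U$, and it vanishes at the apex. Choose $t_1<1$ with $\Pi\cap\{t\ge t_1\}\subset\mathcal U$. For $t\le t_1$, the neighboring rays cover a fixed neighborhood of our ray in the graph. For $t\ge t_1$ we get $\Sigma\ge0$ on the whole arc, and $\Sigma$ increases as one continues down the sides of the square.
\end{proof}

\subsection{Freezing}

\begin{prop}\label{freeze}
Fix $\delta\in(0,\frac23)$ and $K>0$. Let $(i,j,k)\in\Pi_n$ satisfy $k\ge1$ and $j/n\ge Y_{k/n}(i/n)+n^{-2/3+\delta}$. Then, uniformly in $i,j,k$, with $\PP_k$-probability $1-O(n^{-K})$ all entries $b_{i',j'}$ with $j'-j\ge|i'-i|$ vanish.
\end{prop}
\begin{proof}
Put $\rho=\frac12n^{-2/3+\delta}$ and $t_0=(k-1)/n$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Set
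$$\varphi(x,y)=\chi\Big(\frac{y+x-(j+i)/n}{\rho}\Big)\,\chi\Big(\frac{y-x-(j-i)/n}{\rho}\Big),$$
cut off far away from $\Pi$. The sum $\sum\varphi\,b$ is an average of corner sums over quadrants that contain ours. So it is non-negative, and at least $1$ if the conclusion fails. It suffices to show that $\E_k\sum\varphi\, b=O(n^{-K})$.

Let $R'$ be the linearization of $R$ at $0$. By Proposition \ref{back}, $n^2R'$ expands as $\Box+\sum_{r\ge1}n^{-r}L_r$. Here $L_r$ is a differential operator of order at most $r+2$, and $L_1$ has order $2$. Extend the coefficients to $\R^2\times[0,1]$, constant outside a compact set. Put $\phi=\sum_{l\le L}n^{1-l}\phi_l$, where for $t\ge t_0$
$$\Box\phi_l=-\sum_{r=1}^lL_r\phi_{l-r},$$
with Cauchy data at $t_0$ given by
$$\phi_l=0,\qquad \partial_t\phi_0=\varphi,\qquad
\partial_t\phi_l=-\sum_{r=1}^l\frac{\partial_t^{r+1}\phi_{l-r}}{(r+1)!}\quad(l\ge1).$$
The energy estimate for $\Box$ gains one derivative. So the term of index $r$ costs at most $3r/2$ derivatives. By induction, all space-time derivatives of order $a\ge1$ satisfy
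$$\sup_t\|\partial^a\phi_l\|_{L^2}\le C_{a,l}\,\rho^{1-a-3l/2}.$$
By Taylor's formula and the Sobolev inequality, both $R'[\phi]$ and $\phi|_{t=k/n}-\varphi$ are $O\big(n^C(n\rho^{3/2})^{-L}\big)$, with $C$ independent of $L$. Since $n\rho^{3/2}=2^{-3/2}n^{3\delta/2}$, this is smaller than any given power of $n$ when $L$ is large.

The region $\Pi\cap\{y\le Y_t(x)\}$ shrinks as $t$ increases. Its lateral boundary is characteristic for $\Box$, the outward conormals being $\nu$ and $(\pm1,\pm1,1)$. At time $t_0$, $\varphi$ vanishes on this region. By the energy estimate in the region, every $\phi_l$ vanishes there, and in particular at the apex. Finally, the linearization of Lemma \ref{error} gives
$$\Big|\phi_{0,0,n}-\E_k\sum\phi|_{t=k/n}\,b\Big|\le\sum|R'[\phi]| .$$
The proposition follows.
\end{proof}

\section{From the $T$-system to the KP equation}

\subsection{The limiting cumulants}

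Fix a ray, and rescale $\nu$ so that $\Gamma=1$. This does not change $\ell_\perp$ or $\ell_\parallel$. Put
$$\ep=n^{-1/3},\qquad \xi=\Sigma/\ep^2,\qquad s=\Upsilon/\ep,\qquad \sigma=\int_0^t\frac{\Lambda}{2\nu_t}\,dt .$$
The map $t\mapsto\sigma$ is a diffeomorphism of $[0,1]$. Let $J=\nu_t(\nu_y^2-\nu_x^2)|_{t=0}$. For $\psi\in C_c^\infty(\R^2)$ define
$$X_n(\psi)=2J\ep^3\sum_{{\rm cells}\ (i,j)}\psi(\xi,s)\,H_{i,j},$$
where $\xi,s$ are evaluated at $(i/n,j/n,0)$.

Let $\mathcal E$ be the space of smooth functions $f(\xi,s,\sigma)$ on $\R^2\times[0,1]$ with the following property. For every derivative $\partial^af$ and every $r\ge0$ there is an $N$ such that
$$|s^r\partial^af|\le C_A(1+|\xi|)^Ne^{-A\xi_+}\qquad\hbox{for all }A>0 .$$
Here $\xi_+=\max(\xi,0)$. Define $\mathcal E_0$ likewise for functions of $(\xi,s)$. Both spaces are stable under products, derivatives, multiplication by polynomials, and $\partial_\xi^{-1}=-\int_\xi^\infty$.

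\begin{lemma}\label{lin}
For $G\in\mathcal E$ and $f^0\in\mathcal E_0$, the problem
$f_{\xi\sigma}+f_{ss}+\frac1{12}f_{\xi\xi\xi\xi}=G$, $f|_{\sigma=0}=f^0$, has a unique solution in $\mathcal E$.
\end{lemma}
\begin{proof}
A function belongs to $\mathcal E$ exactly when, for all $a>0$, $e^{a\xi}f$ is a smooth family of Schwartz functions, each of whose seminorms is $O(a^{-N})$ as $a\to0$ for some $N$. For $\hat f=\iint e^{k\xi-ils}f\,d\xi\,ds$ with ${\rm Re}\,k=a$, the equation reads
$$\partial_\sigma\hat f=\Big(\frac{k^3}{12}-\frac{l^2}{k}\Big)\hat f-\frac{\hat G}{k}.$$
The bracket has real part at most $a^3/12$. So the propagator is bounded, and its derivatives grow polynomially in $|k|,|l|,a^{-1}$. Duhamel's formula then preserves the seminorm bounds. The propagator is holomorphic in $k$, so the solution does not depend on $a$.
\end{proof}

By this lemma, there is a unique formal series $f=\sum_{m\ge1}\tau^mf_m$ with $f_m\in\mathcal E$ that solves the KP equation
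\begin{equation}\label{KP}
f_{\xi\sigma}+f_{ss}+\tfrac1{12}f_{\xi\xi\xi\xi}+\tfrac12f_{\xi\xi}^2=0,\qquad f|_{\sigma=0}=-\tau\,\partial_\xi^{-3}\psi .
\end{equation}
It depends on $\psi$ alone.

\begin{thm}\label{cum}
For any admissible weights, any ray and any $m\ge1$, the $m$-th cumulant of $X_n(\psi)$ converges to $m!\,f_m(0,0,1)$.
\end{thm}

\subsection{A formal solution}

Let $\Delta_x,\Delta_y,\Delta_t$ be the second central differences of mesh $1/n=\ep^3$. For a function $f$ of $(x,y,t)$,
$$R[f]=\Delta_tf-\log\big(p_{i,j,k}e^{\Delta_xf}+q_{i,j,k}e^{\Delta_yf}\big).$$
We construct a formal series in $\tau$ and $\ep$ such that
\begin{equation}\label{formal}
R[f]=0,\qquad f|_{t=0}=0,\qquad (\Delta_y-\Delta_x)\big(f|_{t=1/n}\big)=2J\ep^3\tau\psi .
\end{equation}
In the last condition the arguments $\xi,s$ of $\psi$ are evaluated at $t=0$.

Such data launch two waves. One follows the ray, and the other moves away into the frozen corner. To describe the second, put $v=t/\ep^2$ and $c=2\nu_t|_{t=0}$. Let $\mathcal G$ be the space of smooth functions $g(\xi,s,v)$, $v\ge0$, defined like $\mathcal E$ but with the bound
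$$|s^r\partial^ag|\le C_A(1+|\xi|+v)^Ne^{-A(\xi+cv)_+}.$$
It is stable under products, derivatives, and multiplication by polynomials or by elements of $\mathcal E_0$. We look for
$$f=f^{\rm out}+g=\sum_{m\ge1,\,l\ge0}\tau^m\ep^l\big(f_{m,l}(\xi,s,\sigma)+g_{m,l}(\xi,s,v)\big),$$
with $f_{m,l}\in\mathcal E$ and $g_{m,l}\in\mathcal G$.

\medskip\noindent\emph{The outer equation.}
We have $\Delta_a=2\cosh(\ep^3\partial_a)-2$, and on functions of $(\xi,s,t)$,
$$\ep^3\partial_a=\ep\,\Sigma_a\partial_\xi+\ep^2\,\Upsilon_a\partial_s+\ep^3\delta_{a,t}\,\partial_t .$$
Expand all coefficients, including those of Proposition \ref{back}, by Taylor's formula in $(\Sigma,\Upsilon)=(\ep^2\xi,\ep s)$. Then $R[f^{\rm out}]$ is a formal series with coefficients in $\mathcal E$. By Lemma \ref{coord}(1) it has no term below order $\ep^4$. The term of order $\ep^4$, for $f=\sum_m\tau^mf_{m,0}$, is
$$2\Sigma_tf_{\xi t}+\langle d\Upsilon,d\Upsilon\rangle f_{ss}
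+\frac{\nu_t^4-p\nu_x^4-q\nu_y^4}{12}f_{\xi\xi\xi\xi}-\frac{pq}{2}(\nu_x^2-\nu_y^2)^2f_{\xi\xi}^2,$$
with coefficients taken on the ray. As $\nu$ is null, $\nu_t^4-p\nu_x^4-q\nu_y^4=-\Lambda$. By Lemma \ref{coord}(2), the expression is thus $-\Lambda$ times the left side of \eqref{KP}. This is the step where the dependence on the weights disappears.

In general, the vanishing of the coefficient of $\tau^m\ep^{l+4}$ is an equation for $f_{m,l}$ as in Lemma \ref{lin}. Its right side involves only $f_{m',l'}$ with $m'\le m$, $l'\le l$ and $(m',l')\ne(m,l)$.

\medskip\noindent\emph{The layer equation.}
In $R[f^{\rm out}+g]-R[f^{\rm out}]$ we also expand the coefficients and $f^{\rm out}$ in $t=\ep^2v$. This gives a formal series with coefficients in $\mathcal G$. Since $\ep^3\partial_t=\ep(\Sigma_t\partial_\xi+\partial_v)+O(\ep^2)$ on $g$, the coefficient of $\tau^m\ep^{l+2}$ vanishes when
$$\partial_v(\partial_v-c\,\partial_\xi)\,g_{m,l}=G,$$
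where $G\in\mathcal G$ involves only indices $l'<l$. Put $G_1=-\int_v^\infty G\,dv\in\mathcal G$. For any $g^0\in\mathcal E_0$, a solution in $\mathcal G$ is
$$g_{m,l}=g^0(\xi+cv,s)+\int_0^vG_1\big(\xi+c(v-v'),s,v'\big)\,dv' .$$

\medskip\noindent\emph{The initial conditions.}
The condition $f|_{t=0}=0$ means $f_{m,l}|_{\sigma=0}=-g^0$. Given this, the coefficient of $\tau^m\ep^{l+1}$ in $f|_{t=1/n}$ is $\partial_vg_{m,l}|_{v=0}=c\,\partial_\xi g^0+G_1|_{v=0}$, plus terms with $l'<l$. The leading term of $\Delta_y-\Delta_x$ is $\ep^2(\nu_y^2-\nu_x^2)\partial_\xi^2$, and $c(\nu_y^2-\nu_x^2)=2J$. So the last condition in \eqref{formal} reads
$$\partial_\xi^3g^0=\delta_{m,1}\delta_{l,0}\,\psi+\hbox{terms with }l'<l .$$
This determines $g^0\in\mathcal E_0$.

All terms are therefore determined by induction on $l$, and for fixed $l$ by induction on $m$. For $l=0$ we obtain exactly \eqref{KP}, so $f_{m,0}=f_m$.

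\subsection{Proof of Theorem \ref{cum}}

Fix $m_0$ and $K$. Let $\chi_0$ be a smooth function supported in a thin tube inside $\mathcal U$, equal to $1$ near the ray. Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,-3]$ and to $1$ on $[-2,\infty)$. Truncate the formal solution to $m\le m_0$, $l\le L$, and multiply it by $\chi_0\,\chi_1(n^{-\delta}\xi)$. Call the result $\tilde f=\sum_m\tau^m\tilde f_m$. It vanishes on level $0$.

Consider the coefficients of $\tau^m$, $m\le m_0$, in the errors made by $\tilde f$ in the first and third equations of \eqref{formal}. Where $\xi\ge-n^\delta$, they are Taylor remainders, including those of $\chi_0$. Each is at most $\ep^L$ times a polynomial in $|\xi|,|s|,v$ times a product of derivatives of functions in $\mathcal E$ or $\mathcal G$. The variable $v$ occurs only together with a factor in $\mathcal G$. So these errors are $O(\ep^Ln^{N\delta})$, where $N$ depends on $L$ and $m_0$ but not on $\delta$. Choose $L$ large and then $\delta$ small. For large $n$ we obtain:
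\begin{enumerate}
\item $|\tilde f_m|\le n$ everywhere, so that all errors are $O(n^{m_0})$;
\item the errors vanish outside $\mathcal U$, and are $O(n^{-K})$ where $\xi\ge-n^\delta$.
\end{enumerate}
Where $\xi<-n^\delta$, Lemma \ref{side} and Proposition \ref{freeze} apply. There $b_{i,j}$ (under $\PP_{k+1}$) and $H_{i,j}$ (under $\PP_1$) vanish except with probability smaller than any power of $n$.

Hence the coefficients $E_{k,m}$ of $\tau^m$ in the variables $E_k$ of Lemma \ref{error} satisfy $\E_{k+1}|E_{k,m}|=O(n^{2-K})$. Likewise, \eqref{bH} and a summation by parts give
$$Q_1(\tilde f)=\sum_{\rm cells}H_{i,j}\,(\Delta_y-\Delta_x)\big(\tilde f|_{t=1/n}\big)=\tau X_n(\psi)+\sum_m\tau^mE_{0,m},$$
with $\E_1|E_{0,m}|=O(n^{3-K})$.

Now take the coefficient of $\tau^m$ in the identity of Lemma \ref{error}, with $k_0=1$. Each term on the right is a polynomial in mixed moments of the coefficients of $Q_{k+1}(\tilde f)$ and $E_k$, and every monomial contains some $E_{k,m'}$. By (1), all these variables are bounded by a power of $n$ depending only on $m_0$. The same applies to $\log\E_1e^{Q_1(\tilde f)}-\log\E_1e^{\tau X_n(\psi)}$. We conclude that
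$$\frac1{m!}\,\partial_\tau^m\log\E_1e^{\tau X_n(\psi)}\Big|_{\tau=0}=\tilde f_m({\rm apex})+O(n^{C-K}),$$
where $C$ depends only on $m_0$. Take $K>C$. At the apex $\xi=s=0$, $\sigma=1$ and $v=\ep^{-2}$, so $\tilde f_m({\rm apex})=f_m(0,0,1)+O(\ep)$. \qed

\section{From cumulants to the Airy process}

\subsection{Universality of the height function}

Let $h_n(u,z)$ be the number of paths passing through or above the point $n(x,y)$, where
$$x=x_0+\ell_\parallel\,\ep u,\qquad y=Y(x)+\ell_\perp\ep^2z .$$
Thus $h_n(u,z)\ge1$ if and only if $z\le\gamma_n(u)$.

\begin{prop}\label{univ}
The random measures $h_n\,du\,dz$ converge in law, for the vague topology, to a random measure $\mathfrak h$. Its law depends neither on the admissible weights nor on the ray.
\end{prop}
\begin{proof}
Uniform weights are admissible, with $F=\frac12t^2\log2$. For them, $H_{i,j}$ counts the points of a Krawtchouk ensemble in a half-line \cite[Section 2]{J02}. This ensemble is determinantal with a Hermitian kernel, so $H_{i,j}$ is a sum of independent Bernoulli variables \cite{HKPV}. Hence $\|H_{i,j}\|_{L^m}\le C(\E H_{i,j}+m)$. Let $\psi^*\in C_c^\infty$ majorize $|\psi|$. By Minkowski's inequality, and Theorem \ref{cum} for the mean,
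$$\|X_n(\psi)\|_{L^m}\le C\,\E X_n(\psi^*)+Cm\le C'm .$$
So the limiting moments given by Theorem \ref{cum} determine a unique law. They are the same for all admissible weights and rays. Therefore $X_n(\psi)$ always converges to that law, and by linearity in $\psi$ the convergence is joint.

By Lemma \ref{coord}(2),(3), we have $\xi=u^2-z+O(\ep)$ and $s=2u+O(\ep)$ on compact sets. The squares $|i'-i|+|j'-j|\le1$ centered at cells tile the plane, and have area $2J\ep^3(1+O(\ep))$ in the variables $(\xi,s)$. On such a square, $h_n$ lies between $H_{i,j+2}$ and $H_{i,j-2}$. It follows that, for $\psi\ge0$,
\begin{equation}\label{riem}
\Big|X_n(\psi)-2\iint\psi(u^2-z,2u)\,h_n(u,z)\,du\,dz\Big|\le C\ep\,X_n(\psi^{**}),
\end{equation}
where $\psi^{**}\ge0$ is a test function equal to $1$ near the support of $\psi$. The right side tends to $0$ in $L^1$.
\end{proof}

\subsection{Resampling the top path}

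\begin{lemma}\label{gibbs}
Let $P_1,P_2$ be cells whose abscissae differ by $L\le Rn^{2/3}$. Condition on the top path visiting $P_1$ and $P_2$, on its portions outside this interval, and on all other paths. The probability that it falls more than $r\sqrt L$ below the segment $[P_1,P_2]$ is at most $Ce^{-cr^2}$, where $C,c>0$ depend only on $R$ and the weights.
\end{lemma}
\begin{proof}
Give each step the weight of its edge, divided by the weight of the north side of its final cell. The conditional law is that of a weighted path from $P_1$ to $P_2$, conditioned to stay above the second path. Two paths from $P_1$ to $P_2$ can cross only at vertices, so taking their maximum and minimum preserves the product of their weights. By the FKG inequality, removing the conditioning can only increase the probability in question.

For the unconditioned path, fix the number of steps of each of the three kinds. Let $d$ be the largest deviation of the partial counts of these kinds from their linear interpolation. The path stays within $O(d+1)$ of the segment. For a uniformly random ordering of the steps, $\PP(d>r\sqrt L)\le Ce^{-cr^2}$, by the maximal inequality for sampling without replacement \cite{Ser}.

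The logarithm of the weight of a step at $P$ is $g(P/n)+O(1/n)$, where $g$ is smooth and depends on the kind of step. Expand $g$ to first order at $P_1/n$ and sum by parts. The logarithm of the weight of the path is then a constant plus
$$O\big(Ld/n+L^3/n^2+L/n\big)=O\big(1+d/\sqrt L\big).$$
So the Gaussian tail bound for $d/\sqrt L$ survives the reweighting.
\end{proof}

Apply the lemma to the first and last vertices of the top path in an interval. These are determined by the outer portions of the path. For $u$ and $a>0$ in bounded sets we obtain
\begin{equation}\label{second}
\PP\big(\gamma_n(u-a)-2\gamma_n(u)+\gamma_n(u+a)>r\sqrt a\big)\le Ce^{-cr^2}.
\end{equation}
Indeed, the curvature of $Y$ contributes only $O(a^2)$. For $a\le\ep^2$ the bound holds because $\gamma_n$ is $O(1/\ep)$-Lipschitz.

\subsection{Proof of Theorem \ref{main}}

We first show that $(\gamma_n)$ is tight.

\emph{Lower bound.} Let $I$ be an interval of length $1$, and let $z$ be large. For uniform weights and $x_0=0$, Johansson's theorem and Fubini's theorem show that, with probability close to $1$, $\gamma_n>1-z$ on at least half of $I$. Hence $\mathfrak h(I\times[-z,1-z])\ge\frac12$ with probability close to $1$. By Proposition \ref{univ}, for any admissible weights and large $n$, it is then very likely that $\gamma_n>-z-1$ somewhere near $I$.

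Use one such interval on each side of $[-R,R]$. Apply Lemma \ref{gibbs} between the leftmost and the rightmost vertices near these intervals at which $\gamma_n>-z-2$. These vertices are again determined by the outer portions of the path. So $\inf_{[-R,R]}\gamma_n$ is bounded below in probability.

\emph{Upper bound.} By Theorem \ref{cum} and translation invariance of \eqref{KP}, the mean of $X_n(\psi(\cdot+z,\cdot))$ tends to $f_1(z,0,1)$. This tends to $0$ as $z\to\infty$, since $f_1\in\mathcal E$. By \eqref{riem} and the monotonicity of $h_n$ in $z$,
$$\lim_{z\to\infty}\limsup_{n\to\infty}\int_0^1\PP\big(\gamma_n(u+a)\ge z\big)\,da=0 .$$
So for large $z$ we can choose $a=a_n\in(0,1)$ for which $\gamma_n(u+a)\ge z$ is unlikely. Then \eqref{second} on $[u,u+2a]$, with the lower bound at $u+2a$, bounds $\gamma_n(u)$ from above in probability. Thus $\gamma_n(u)$ is tight for each $u$.

\emph{Equicontinuity.} By \eqref{second} and a union bound, the following holds with probability close to $1$ when $K$ is large, uniformly in $n$. For all $a=2^{-j}\le1$ and all $u\in a\Z\cap[-R-3,R+3]$, the second difference in \eqref{second} is at most $Ka^{1/3}$.

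On this event, the increment of $\gamma_n$ over a dyadic interval $[u,u+a]$ is at most $\frac32Ka^{1/3}$ plus half the increment over whichever of $[u-a,u+a]$, $[u-2a,u]$ is dyadic. Iterating up to length $1$ bounds it from above by $C(K+K')a^{1/3}$, where $K'$ is the maximum of $|\gamma_n|$ on the integers of $[-R-4,R+4]$. The mirror argument gives the same bound from below. Hence the $\frac13$-H\"older norm of $\gamma_n$ on $[-R,R]$ is tight.

\emph{Identification.} Let $(\gamma,\mathfrak h)$ be a subsequential limit of $(\gamma_n,h_n\,du\,dz)$. The function $\gamma$ is continuous. The measure $\mathfrak h$ vanishes above its graph, and dominates Lebesgue measure below it. So the graph of $\gamma$ is the boundary of the support of $\mathfrak h$. By Proposition \ref{univ}, the law of $\gamma$ depends neither on the subsequence, nor on the weights, nor on the ray. For uniform weights and $x_0=0$ it is the law of $\mathcal A$, by \cite[Theorem 1.1]{J05}. \qed

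\section{Discussion and conclusion}

\subsection{Examples of admissible weights}

Solved for $F_{tt}$, equation \eqref{pde} is strictly hyperbolic. By the standard stability theory for such equations \cite[Chapter 6]{Hor}, admissibility is preserved under perturbations of the weights that are small in $C^m$, for a fixed large $m$. In particular, for any smooth weights $w$, the weights $w(\eta x,\eta y)$ are admissible when $\eta$ is small. The following examples are far from constant.

\begin{example}\rm
Take $\lambda_a=\mu_a=e^{ha/n}$ with $h\ne0$, the geometric example of \cite[Section 3.3]{DF}. Then $F=\frac14ht^2(x+y)+G(y-x,t)$, where $G(r,t)$ solves the linear equation $G_{tt}-G_{rr}=\log(2\cosh\frac{hr}2)$ with zero data. So the weights are admissible for every $h$, and $p=(1+e^{h(y-x)})^{-1}$. Along a ray, $\nu_t=1$ and $\nu_x+\nu_y=2\cos\chi$ are conserved, and \eqref{ray} integrates to
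$$\sinh\tfrac{h(y-x)}2=\sin\chi\,\sinh\tfrac{h(1-t)}2,\qquad
e^{h(x+y)/2}=\cosh\tfrac{h(1-t)}2+\cos\chi\,\sinh\tfrac{h(1-t)}2 .$$
The frozen boundary therefore has Airy fluctuations around the curve
$$\big(e^{h(x+y)/2}-\cosh\tfrac h2\big)^2+\sinh^2\tfrac{h(y-x)}2=\sinh^2\tfrac h2 .$$
\end{example}

\begin{example}\rm
Let $a_1<a_2<a_3<a_4$ be smooth functions with disjoint ranges, evaluated at $x+y$, $y-x$, $-x-y$, $x-y$ respectively. Take
$$w_N=a_2-a_1,\qquad w_W=a_3-a_2,\qquad w_S=a_4-a_3,\qquad w_E=a_4-a_1 .$$
This is the deformation by spectral parameters, the genus zero case of \cite{BdT}. Here $\lambda+\mu=(a_3-a_1)(a_4-a_2)$, with all arguments increased by $t$. The ansatz $F=F^+(x+y,t)+F^-(x-y,t)$ reduces \eqref{pde} to two linear wave equations, so these weights are admissible. They remain so when $w_N$ and $w_E$ are multiplied by functions of $x$ and of $y$ that are close to $1$ in $C^m$. Theorem \ref{main} thus covers mixtures of the two deformations considered in \cite{DF}.
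\end{example}

\begin{example}\rm
Take $\mu=1$ and $\lambda=\lambda(x)\ge1$, constant outside a compact set. Then $r=\log\lambda+F_{xx}$ and $m=F_{xt}$ solve $r_t=m_x$, $m_t=p\,r_x$, with $p=e^r/(1+e^r)$. We follow Lax \cite{Lax}. The Riemann invariants $I_\pm=m\pm\int\sqrt p\,dr$ are constant along characteristics, which gives $p\ge\frac12$. Along the same characteristics, $W=p^{1/4}\partial_xI_\pm$ satisfies
$$\dot W=\tfrac14\,q\,p^{-1/4}\,W^2,$$
and initially $W=\pm p^{3/4}\lambda'/\lambda$. The coefficient is at most $2^{1/4}/8<\frac16$. Hence every such profile with $|\lambda'/\lambda|\le6$ is admissible. On the other hand, if $\lambda$ stays in a fixed bounded range and $|\lambda'(0)|$ is large, then $W$ blows up inside $\Pi$, and the weights are not admissible.
\end{example}

\subsection{Conclusion and perspectives}

The weights enter Theorem \ref{main} only through the arc and two scale factors. The reason is Lemma \ref{coord}: because the background $p$ itself comes from a solution of the $T$-system, the variable coefficient equation along a ray is exactly KP in suitable coordinates.

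Two cases are not treated here. At the four points where the curve touches the boundary, $\Lambda$ vanishes, and we expect the GUE corners process. For non-admissible weights, the $T$-system should develop rapid oscillations after the breakdown of \eqref{pde}, and Proposition \ref{back} would have to be replaced by a modulated multi-phase expansion.

Finally, Lemma \ref{error} uses only that the solution is a Laurent polynomial with positive coefficients and bounded exponents. It may therefore give access to edge fluctuations for other recurrences with this property, such as the cube recurrence.

\end{document}
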